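\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\codim}{\mathop{\rm codim}\nolimits}
\newcommand{\mult}{\mathop{\rm mult}\nolimits}
\newcommand{\ord}{\mathop{\rm ord}\nolimits}
\newcommand{\Nklt}{\mathop{\rm Nklt}\nolimits}
\newcommand{\Bs}{\mathop{\rm Bs}\nolimits}
\newcommand{\lct}{\mathop{\rm lct}\nolimits}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cO}{{\cal O}}
\begin{document}

\begin{center}
\Large\bf Birational maps of smooth Fano\\
complete intersections of arbitrary index
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.5cm}

\begin{quote}\small
Let $V$ be any smooth Fano complete intersection of index $r$ and
dimension at least $8r^2(6r+5)$, with no restriction on the number
or the degrees of its equations. We show that a birational map from
$V$ to a Mori fibre space either is an isomorphism or has
indeterminacy locus of codimension at most $r$. This bound on the
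codimension is attained for every $r\geq 2$. The same method shows
that, in large dimension, log canonical thresholds on $V$ are
asymptotically determined in small codimension.

Bibliography: 20 titles.
\end{quote}

\section*{Introduction}

{\bf 0.1. Statement of the main result.} We work over ${\mathbb C}$.
Throughout the paper
$$
V\subset{\mathbb P}^{M+k}
$$
is a smooth Fano complete intersection of dimension $M\geq 3$, given
by equations of degrees $d_1,\dots,d_k\geq 2$. If $H$ is the
hyperplane class, then $\mathop{\rm Pic}V={\mathbb Z}H$ and
$K_V=-rH$, where $r=M+1-\sum(d_i-1)\geq 1$ is the {\it index}. Since
$d_i\leq 2^{d_i-1}$, we have
\begin{equation}\label{degree}
d=\deg V\leq 2^{M+1-r},
\end{equation}
with equality for intersections of quadrics.

{\bf Theorem 1.} {\it Assume that $M\geq 8r^2(6r+5)$. Let
$\chi\colon V\dashrightarrow V'$ be a birational map onto the total
space of a Mori fibre space. Then either $\chi$ is an isomorphism, or
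its indeterminacy locus has a component of codimension at most $r$ in
$V$.}

No generality is assumed, and the bound on $M$ does not involve $k$.
For $r\geq 2$ the conclusion is optimal. Indeed, the blow up of a
general linear section of codimension $r$ is a Mori fibre space over
${\mathbb P}^{r-1}$, and the inverse of the blow up is undefined
exactly on that section. For $r=1$ the second alternative cannot
occur, so we obtain the following special case.

{\bf Corollary 1.} {\it Every smooth Fano complete intersection of
index one and dimension at least $88$ is birationally superrigid.}

This covers, in large dimension, all smooth members of the three series
$2\cdot\ldots\cdot 2$, $2\cdot\ldots\cdot 2\cdot 3$ and
$2\cdot\ldots\cdot 2\cdot 4$, which were left open in \cite{P13} even
for generic members.

Two things are not proved here. Pukhlikov's conjecture for index one
is not settled in dimensions below $88$, where finitely many families
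remain. For $r\geq 2$ we do not classify the Mori structures on $V$.
We show that every birational map in question, other than an
isomorphism, has a base subvariety whose codimension and relative
degree are bounded in terms of $r$ alone.\vspace{0.3cm}

{\bf 0.2. Maximal singularities and log canonical thresholds.} For a
prime divisor $E$ over $V$, let $A(E)$ be its log discrepancy. It is
at least the codimension of the centre of $E$. An exceptional divisor
$E$ is a {\it maximal singularity} of a mobile linear system
$\Sigma\subset|nH|$ if
\begin{equation}\label{NF}
r\ord_E\Sigma>n(A(E)-1).
\end{equation}

{\bf Theorem 2.} {\it Let $\Sigma\subset|nH|$ be a mobile linear system
with a maximal singularity.

{\rm (i)} If $M\geq 8r^2(6r+5)$, then there is an irreducible
subvariety $B\subset V$ with
$$
2\leq\codim B\leq r,\qquad \mult_B\Sigma>\frac{n}{r+1}.
$$

{\rm (ii)} Under the same assumption there is an irreducible subvariety
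$B\subset V$ with
$$
2\leq\codim B\leq r,\qquad \mult_B\Sigma\geq\frac{n}{2^{r-1}r},\qquad
\frac{\deg B}{\deg V}\leq(2^rr)^r.
$$

{\rm (iii)} If $M\geq 256r+8$, then there is an irreducible subvariety
$B\subset V$ with}
$$
2\leq\codim B\leq 2r-1,\qquad \mult_B\Sigma>\frac{n}{2r}.
$$

Theorem 1 follows from (i). Take a very ample complete system
$|-mK_{V'}+D|$, where $D$ is the pull back of an ample divisor from the
base, and let $\Sigma$ be its strict transform on $V$. Then
$\Bs\Sigma$ is the indeterminacy locus of $\chi$. If $\chi$ is not an
isomorphism, $\Sigma$ has a maximal singularity by the Noether--Fano
inequality \cite[Theorem 4.2]{Corti}. In the same way, (iii) gives a
version of Theorem 1 in a range of dimensions that is linear in $r$.

The method is not limited to mobile systems. It also gives a statement
of Lefschetz type for arbitrary divisors.

{\bf Theorem 3.} {\it Let $b$ be an integer with $1\leq b<M/2$, and
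let $\Delta\sim_{\Q}bH$ be an effective $\Q$-divisor. Assume that
$(V,\Delta)$ is log canonical at the generic point of every subvariety
of codimension less than $b$. Then}
$$
\lct(V;\Delta)\geq\frac{1}{1+8\sqrt{2b/M}}.
$$

The right hand side cannot be replaced by $1$. On a smooth
hypersurface of degree $M+1$, a hyperplane section which is a cone has
threshold $M/(M+1)$.

Theorems 2 and 3 are both derived from one existence theorem for linear
systems. For $1\leq j\leq M$ set
$$
\varepsilon_j(E)=\sup\left\{\frac{\ord_E\Lambda}{p}\ \Big|\
p\geq 1,\ \Lambda\subset|pH|,\ \codim\Bs\Lambda\geq j\right\}.
$$
These numbers do not increase with $j$. They are a variant of the
successive minima of Ambro and Ito \cite{AI}. From now on
$q=\lceil M/2\rceil$.

{\bf Theorem 4.} {\it Let $b$ and $\Delta$ be as in Theorem 3, and let
$E$ be a prime divisor over $V$ with $\xi=\ord_E\Delta-A(E)>0$. Then
the centre of $E$ has codimension at least $q$, and for
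$b\leq j\leq q-1$}
\begin{equation}\label{minima}
\varepsilon_{j+1}(E)\geq\frac{\xi}{2b}\sqrt{\frac{b+1/4}{j+1/4}}.
\end{equation}
\vspace{0.1cm}

{\bf 0.3. Plan of the paper and historical remarks.} In \S1 we deduce
Theorems 2 and 3 from Theorem 4. The idea is as follows. If $\xi$ is a
fixed fraction of $A=A(E)$, then (\ref{minima}) gives $q$ properly
intersecting divisors, each vanishing along $E$ to order about
$A/\sqrt{q}$ per unit of degree. By (\ref{degree}), B\'ezout's theorem
allows only about $4A/q$. These divisors play the role that hypertangent
divisors play in \cite{P13}. However, they are built from the
singularity itself and not from the equations of $V$, so no regularity
conditions are needed.

Theorem 4 is proved in \S\S2--4. In \S2 we show that the non-klt locus
of a divisor of degree $c$ cannot have codimension strictly between $c$
and $M/2$. In \S3 we bound the negativity of the canonical class of a
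subvariety of $V$ in terms of its codimension. In \S4 this bound is
used to construct adjoint systems with small base loci. The result of
\S2 then allows us to iterate the construction.

The method of maximal singularities goes back to the work of Iskovskikh
and Manin on quartic threefolds \cite{IM}. Superrigidity of all smooth
hypersurfaces of index one was established by de Fernex \cite{dF}.
Pukhlikov proved it for generic complete intersections of index one in
most families \cite{P01,P13}, and conjectured it for all smooth ones of
dimension at least five. Without generality assumptions, it was obtained
by Suzuki \cite{Suz} under numerical conditions on the degrees, and by
Zhuang \cite{Zh} for $M\geq 10k$. These two papers use multiplicity
bounds along subvarieties whose dimension is large compared with $k$.
Such bounds say nothing when $k$ is close to $M$.

For index two, Pukhlikov \cite{P16} described the rationally connected
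fibrations on generic hypersurfaces of large dimension. The main step
there is to produce a base subvariety of codimension two and high
multiplicity. Theorem 2 is a counterpart of that step for all indices,
all multidegrees and all smooth varieties, with a less precise
description of the subvariety.

Several ideas below come from earlier work. The local inequality in \S1
is due to de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM}. Nadel
vanishing was applied to superrigidity in \cite{dF,Zh}. The use of
vanishing theorems together with the normal bundle sequence, to
constrain subvarieties with negative canonical class, follows Beheshti
and Starr \cite{BS} and Beheshti and Riedl \cite{BR}. The bound of \S3 is
closely related to the de Jong--Debarre conjecture on lines, recently
proved for hypersurfaces by Yu \cite{Yu}; here it serves only as a tool.
The argument of Sec.~4.1 is a quantitative form of the uniruledness of
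adjoint base loci, due to Takayama \cite{Tak} and to Boucksom, Broustet
and Pacienza \cite{BBP}.

\section*{\S1. Exclusion of maximal singularities}

Here Theorem 4 is taken for granted, and Theorems 2 and 3 are derived
from it.\vspace{0.3cm}

{\bf 1.1. Conventions and an intersection estimate.} We write
$\Nklt(V,\Delta)$ for the locus where the pair is not klt. A {\it general
$\Q$-member} of a linear system $\Lambda\subset|pH|$ is a divisor
$$
G=\frac{1}{Np}(D_1+\dots+D_N)\sim_{\Q}H,
$$
where $N$ is large and the $D_i\in\Lambda$ are general. Clearly
$\ord_EG\geq\frac1p\ord_E\Lambda$. Fix $\Delta$ and $t>0$. By Bertini's
theorem on a log resolution, for $N\gg0$ the pairs $(V,\Delta+tG)$ and
$(V,\Delta+\frac tp\Lambda)$ have the same non-klt locus and the same
non-log-canonical locus. In particular,
\begin{equation}\label{bertini}
\Nklt(V,\Delta+tG)\subset\Nklt(V,\Delta)\cup\Bs\Lambda.
\end{equation}
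We also use a standard fact. If $t\mult_B\Lambda\leq 1$, then
$(V,t\Lambda)$ is canonical, hence log canonical, at the generic point
of $B$. If the inequality is strict, the pair is klt there.

{\bf Lemma 1.1.} {\it Suppose that the centre $Z$ of $E$ has codimension
at least $s$. Then
$$
\varepsilon_1(E)\cdots\varepsilon_s(E)\leq
d\left(\frac{A(E)}{s}\right)^s.
$$
If $\codim Z=s$, then $d$ can be replaced by $d/\deg Z$.}

{\bf Proof.} For $j=1,\dots,s$ take a system $\Lambda_j\subset|p_jH|$
with $\codim\Bs\Lambda_j\geq j$ and $\nu_j=\ord_E\Lambda_j>0$. General
members $D_j\in\Lambda_j$ intersect in codimension $s$. Let $o\in Z$,
and let $S$ be the section of $V$ by $M-s$ general hyperplanes through
$o$. Then $S$ is smooth at $o$, and $S\cap D_1\cap\dots\cap D_s$ is
finite.

Let $g_j$ be a local equation of $D_j$ at $o$, and put
$$
\nu=\nu_1\cdots\nu_s,\qquad
{\mathfrak a}=(g_1^{\nu/\nu_1},\dots,g_s^{\nu/\nu_s}).
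$$
Since $\ord_E{\mathfrak a}\geq\nu$, we have
$\lct_o({\mathfrak a})\leq A(E)/\nu$. Restriction to $S$ does not
increase the threshold \cite[Sec.~9.5]{Laz}. By \cite{dFEM}, an ideal of
finite colength and threshold $c$ at a smooth point of an
$s$-dimensional variety has multiplicity at least $(s/c)^s$. Hence
$$
\nu^{s-1}(D_1\cdots D_s\cdot S)_o\geq\left(\frac{s\nu}{A(E)}\right)^s.
$$
The total intersection number is $dp_1\cdots p_s$, which gives the first
claim. If $\codim Z=s$, take for $S$ a general linear section and add up
the contributions of the $\deg Z$ points of $S\cap Z$.
Q.E.D.\vspace{0.3cm}

{\bf 1.2. Proof of Theorem 3 and of Theorem 2, (iii).} Let $E$ and
$\xi>0$ be as in Theorem 4, and put $A=A(E)$. The estimate
(\ref{minima}) for $j=q-1$, Lemma 1.1 and (\ref{degree}) give
$$
\frac{\xi}{2\sqrt{bq}}\leq\varepsilon_q(E)\leq\frac{4A}{q}.
$$
Therefore
\begin{equation}\label{excess}
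\xi\leq 8A\sqrt{2b/M}.
\end{equation}
Thus $\ord_E\Delta\leq(1+8\sqrt{2b/M})A(E)$ for every $E$, which proves
Theorem 3.

Now let $M\geq 256r+8$, and suppose that no subvariety as in Theorem 2,
(iii) exists. Let $G$ be a general $\Q$-member of $\Sigma$. Then
$\Delta=2rG$ satisfies the assumptions of Theorem 3 with $b=2r$. For a
maximal singularity $E$, the inequality (\ref{NF}) gives
$\xi>A-2\geq0$. So $A\geq M/2$ by Theorem 4, and (\ref{excess}) yields
$$
1-\frac4M<16\sqrt{r/M}.
$$
Squaring, we get $M-8<256r$, a contradiction. Q.E.D.\vspace{0.3cm}

{\bf 1.3. The optimal codimension.} We now use all the estimates
(\ref{minima}), and not only the last one.

{\bf Proposition 1.1.} {\it Let $M\geq 8r^2(6r+5)$ and let
$\Sigma\subset|nH|$ be mobile. Assume that $(V,\frac{r+1}{n}\Sigma)$ is
log canonical at the generic point of every subvariety of codimension at
most $r$. Then the centre of every maximal singularity of $\Sigma$ has
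codimension at most $r$.}

{\bf Proof.} Put $b=r+1$ and $\beta=b+\frac14$. The assumption on $M$
gives
\begin{equation}\label{qbound}
q\geq 24r^2\left(b-\tfrac16\right)\geq 22b.
\end{equation}
Suppose that $E$ is a maximal singularity whose centre has codimension at
least $b$. Then $A=A(E)\geq b$. Let $G$ be a general $\Q$-member of
$\Sigma$. By (\ref{NF}),
$$
\ord_E(bG)-A>\xi_0=\frac{A-b}{r}\geq 0.
$$
So Theorem 4 applies to $\Delta=bG$. In particular $A\geq q$, whence
$\xi_0\geq(1-b/q)A/r$.

As $\Sigma$ is mobile, $\varepsilon_1(E)\geq\varepsilon_2(E)\geq\xi_0$.
For $3\leq j\leq b$ we have
$\varepsilon_j(E)\geq\varepsilon_{b+1}(E)\geq\xi_0/(2b)$. Combining this
with (\ref{minima}), we obtain
$$
\varepsilon_1(E)\cdots\varepsilon_q(E)\geq
4b^2\left(\frac{\xi_0}{2b}\right)^q\Pi^{-1/2},\qquad
\Pi=\prod_{j=b}^{q-1}\frac{j+1/4}{\beta}.
$$
From
$\ln(j+\frac14)\leq\frac12\ln(j(j+1))\leq\int_j^{j+1}\ln x\,dx$ we get
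$$
\Pi\leq\left(\frac qe\right)^q\left(\frac eb\right)^b\beta^{b-q}\leq
\left(\frac{q}{e\beta}\right)^qe^{\beta}.
$$
By (\ref{degree}), $d\leq 4^q2^{2-b}$. Substituting these estimates in
Lemma 1.1 with $s=q$, we arrive at
\begin{equation}\label{final}
\left(\frac{e\beta q}{64b^2r^2}\right)^{q/2}\leq
\left(1-\frac bq\right)^{-q}\frac{e^{\beta/2}}{2^bb^2}.
\end{equation}

Let us check that (\ref{final}) is false. By (\ref{qbound}), the
logarithm of its right hand side is at most
$$
\left(\frac{22}{21}+\frac12-\ln2\right)b+\frac18-2\ln b<0.855\,b-1.2.
$$
Again by (\ref{qbound}), the logarithm of its left hand side is at least
$$
\frac q2\left[\ln\frac{3e}{8}+
\ln\left(1+\frac{1}{12b}-\frac{1}{24b^2}\right)\right],
\qquad\mbox{where}\quad\ln\frac{3e}8>0.019.
$$
If $r=1$, then $q\geq44$, and this exceeds $22(0.019+0.030)>1$, whereas
$0.855\,b-1.2=0.51$. If $r\geq2$, then $q\geq 96b-16\geq90b$, and it
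exceeds $0.855\,b$. In both cases we have a contradiction. Q.E.D.

The centre $B$ of a maximal singularity satisfies $\mult_B\Sigma>n/r$.
If $(V,\frac{r+1}n\Sigma)$ is not log canonical at the generic point of
$B$, then $\mult_B\Sigma>n/(r+1)$. So Proposition 1.1 implies Theorem 2,
(i).\vspace{0.3cm}

{\bf 1.4. A base subvariety of bounded degree.} Let us prove Theorem 2,
(ii). We use Proposition 4.1, whose proof is independent of this
section. By (i), we have $r\geq2$. Let $G$ be a general $\Q$-member of
$\Sigma$, and put
$$
\kappa_i=\codim\Nklt(V,2^irG),\qquad i=1,\dots,r.
$$
A maximal singularity $E$ satisfies $\ord_E(2rG)>2(A(E)-1)\geq A(E)$.
Since also $2r\geq r+1$, Proposition 1.1 shows that $\kappa_1\leq r$. As
$\Sigma$ is mobile,
$$
r\geq\kappa_1\geq\dots\geq\kappa_r\geq2.
$$
Hence $\kappa_i=\kappa_{i+1}=\kappa$ for some $i\leq r-1$.

Let $B$ be a component of $\Nklt(V,2^irG)$ of codimension $\kappa$. Then
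$\mult_B\Sigma\geq n/(2^ir)$. Choose a divisor $E'$ with centre $B$ and
$\ord_{E'}(2^irG)\geq A(E')$. Apply Proposition 4.1 with
$$
\Delta=2^{i+1}rG,\qquad j=\kappa-1,\qquad \ell=2^{i+1}r+\kappa.
$$
Here $\xi\geq A(E')$, and the base locus of the resulting system has
codimension at least $\kappa$. So
$\varepsilon_\kappa(E')\geq A(E')/\ell$, and Lemma 1.1 gives
$$
\deg B\leq d(\ell/\kappa)^\kappa\leq d(2^rr)^r.
$$
Q.E.D. for Theorem 2.

\section*{\S2. The codimension of the non-klt locus}

Apart from the degree bound (\ref{degree}), the equations of $V$ enter
the proof only through the lemma below. It is applied twice, in this
section and in the next.\vspace{0.3cm}

{\bf 2.1. Differential forms on a complete intersection.} Let $\Phi^p$,
$p\in{\mathbb Z}$, be additive covariant functors from vector bundles on
$V$ to vector spaces. Assume that they take short exact sequences to
long exact sequences, as cohomology does, and that $\Phi^p=0$ for $p<0$.

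{\bf Lemma 2.1.} {\it If $\Phi^p(\cO_V(-m))=0$ for all $0\leq p\leq i$
and all $m\geq i$, then $\Phi^0(\Omega^i_V)=0$.}

{\bf Proof.} Put ${\cal N}=\bigoplus_l\cO_V(-d_l)$ and
${\cal U}=\cO_V(-1)^{\oplus(M+k+1)}$. As $V$ is smooth, the Jacobian
matrix embeds ${\cal N}$ in ${\cal U}$ as a subbundle. By the Euler and
conormal sequences, $\Omega^1_V$ is a subbundle of
${\cal E}={\cal U}/{\cal N}$. So $\Phi^0(\Omega^i_V)$ embeds in
$\Phi^0(\wedge^i{\cal E})$. The Koszul resolution
$$
0\to S^i{\cal N}\to\dots\to{\cal N}\otimes\wedge^{i-1}{\cal U}\to
\wedge^i{\cal U}\to\wedge^i{\cal E}\to0
$$
has length $i$. Its $p$-th term $S^p{\cal N}\otimes\wedge^{i-p}{\cal U}$
is a sum of line bundles $\cO_V(-m)$ with $m\geq i$, so $\Phi^p$
vanishes on it. Splitting the resolution into short exact sequences, we
get $\Phi^0(\wedge^i{\cal E})=0$. Q.E.D.\vspace{0.3cm}

{\bf 2.2. The gap in codimension.} The first application uses duality
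and Nadel vanishing.

{\bf Proposition 2.1.} {\it Let $\Delta\sim_\Q cH$ be effective, and
suppose that $\Nklt(V,\Delta)$ is non-empty of codimension $i$. Then
$i\leq c$ or $i\geq M/2$.}

{\bf Proof.} Suppose that $c<i<M/2$. Let ${\cal J}$ be the multiplier
ideal of $\Delta$, and let $Z$ be the subscheme it defines. Put
$w=\dim Z=M-i$ and
$$
\Phi^p({\cal V})=H^{w-p}\bigl(Z,({\cal V}^\vee\otimes\omega_V)|_Z\bigr)^\vee.
$$
These functors vanish for $p<0$ by dimension. For $m\geq i>c$, the
sheaves $\omega_V(m)$ and ${\cal J}\otimes\omega_V(m)$ have no higher
cohomology, by the theorems of Kodaira and Nadel
\cite[Theorem 9.4.8]{Laz}. Hence neither does $\omega_V(m)|_Z$. Since
$w-p\geq M-2i>0$ for $p\leq i$, Lemma 2.1 applies. Using
$(\Omega^i_V)^\vee\otimes\omega_V\cong\Omega^w_V$, we conclude that
$$
H^w(Z,\Omega^w_V|_Z)=0.
$$
Let $\widetilde W$ be a resolution of a $w$-dimensional component $W$ of
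$Z_{\rm red}$. The pull back map
$H^w(V,\Omega^w_V)\to H^w(\widetilde W,\omega_{\widetilde W})={\mathbb C}$
factors through this group, so it is zero. But it takes $c_1(H)^w$ to
$\deg W\neq0$, a contradiction. Q.E.D.

\section*{\S3. The canonical class of a subvariety}

For a smooth variety of dimension $w$ with a big free class $H$, the
class $K+(w+1)H$ is pseudo-effective. We need a bound for subvarieties
of $V$ that depends on the codimension instead. Pull backs of $H$ are
again denoted by $H$.

{\bf Proposition 3.1.} {\it Let $W\subset V$ be an irreducible
subvariety of codimension $i$, where $1\leq i<M$, and let $\widetilde W$
be a resolution of $W$. Then $K_{\widetilde W}+aH$ is pseudo-effective
for every rational $a>\max\{r-i,\,i+1\}$.}

The proof occupies the rest of the section. Assume that the claim is
false.\vspace{0.3cm}

{\bf 3.1. A Mori fibre space.} Take $N>a$ general hyperplane sections,
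and let $H_1,\dots,H_N$ be their pull backs to $\widetilde W$. The pair
$(\widetilde W,\frac aN\sum H_l)$ is klt, and its log canonical class is
not pseudo-effective. By \cite[Corollary 1.3.3]{BCHM}, a minimal model
program for this pair ends with a $\Q$-factorial klt pair on a variety
$X$ and an extremal contraction $X\to T$ of fibre type.

The images of the $H_l$ belong to the mobile system ${\cal H}$ which
defines the rational map $u\colon X\dashrightarrow V$. Let $H_X$ be the
class of ${\cal H}$. The class $-(K_X+aH_X)$ is ample over $T$. So is
$H_X$, since it is big and the relative Picard number is one.

We claim that
\begin{equation}\label{bs}
\codim_X\Bs{\cal H}>i+1.
\end{equation}
By \cite[Theorem 18.22]{FA}, if a pair $(X,\sum c_lD_l)$ is log
canonical at a point, $K_X$ is $\Q$-Cartier, and the $D_l$ are
$\Q$-Cartier Weil divisors through that point, then
$\sum c_l\leq\dim X$. Apply this to a general transversal slice of a
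component of $\Bs{\cal H}$. All $N$ divisors contain that component, and
their coefficients add up to $a$. So its codimension is at least
$a>i+1$, which proves (\ref{bs}).

Let $F$ be a general fibre of $X\to T$, and put $f=\dim F$. Then
$f\geq i+1$. Indeed, otherwise ${\cal H}$ is free on $F$ by (\ref{bs}).
Then $f-1$ general members cut out a smooth irreducible curve $C$ in the
smooth locus of $F$, and
$$
-2\leq\deg K_C<(f-1-a)(H_X\cdot C)<-2,
$$
which is absurd.\vspace{0.3cm}

{\bf 3.2. A section that avoids the base locus.} Let $S\subset F$ be a
general complete intersection of very ample divisors, of dimension
$i+1$. It has klt singularities, and it meets $\mathop{\rm Sing}X$ in
codimension at least two. By (\ref{bs}) it is disjoint from
$\Bs{\cal H}$. So $u|_S$ is a morphism, and $H=H_X|_S$ is an ample
Cartier class on $S$. Let $K$ be the $\Q$-Cartier Weil divisor
$K_X|_S$, and put
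$$
\Phi^p({\cal V})=H^p\bigl(S,u^*{\cal V}\otimes\cO_S(K+rH)\bigr).
$$
For $m\geq i$ the divisor
$$
D=-K-(r-m)H=-(K+aH)+(a-r+m)H
$$
is ample. The sheaf $\cO_S(-D)$ is Cohen--Macaulay
\cite[Corollary 5.25]{KM}. Serre duality and Kawamata--Viehweg vanishing
therefore give $H^p(S,\cO_S(-D))=0$ for $p\leq i$. By Lemma 2.1,
$\Phi^0(\Omega^i_V)=0$.

On the other hand, where $X$ is smooth and $u$ is defined, the
differential of $u$ gives a map
$$
\cO_X(-K_X)=\wedge^{M-i}T_X\longrightarrow
u^*\wedge^{M-i}T_V=u^*\bigl(\Omega^i_V(r)\bigr).
$$
It is non-zero at a general point of $X$, hence at a general point of
$S$. So we get a non-zero section of $u^*\Omega^i_V\otimes\cO_S(K+rH)$
outside a subset of codimension two in $S$. This sheaf is reflexive, so
the section extends to $S$. Thus $\Phi^0(\Omega^i_V)\neq0$, a
contradiction. Q.E.D. for Proposition 3.1.

\section*{\S4. Adjoint linear systems. Proof of Theorem 4}

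We first turn a divisor that is not log canonical into a linear system
with a small base locus, and then repeat this step.\vspace{0.3cm}

{\bf 4.1. The base locus of an adjoint system.} We need the inequality
of Kawamata \cite[Lemma]{Kaw}, in the following form. Let $(Y,\Gamma)$
be a projective klt pair and $g\colon Y\to Z$ a birational morphism of
projective varieties such that $-(K_Y+\Gamma)$ is $g$-ample. Let $W$ be
an irreducible component of the exceptional locus of $g$. Let $F$ be a
component of a general fibre of $W\to g(W)$, of dimension $f$, with
normalization $F^\nu$. Then for every ample divisor $P$ on $Y$
\begin{equation}\label{kawamata}
(K_{F^\nu}\cdot P^{f-1})\leq((K_Y+\Gamma)\cdot P^{f-1}\cdot F).
\end{equation}
In \cite{Kaw} the image $g(W)$ is a point. One reduces to that case by
cutting $Z$ with $\dim g(W)$ general very ample divisors.

{\bf Proposition 4.1.} {\it Let $\Delta\sim_\Q cH$ be effective, and let
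$E$ be a prime divisor over $V$ with $\xi=\ord_E\Delta-A(E)>0$. Let
$j\geq1$ be an integer and $\ell>c+j$ a rational number. Then for some
$p\geq1$ there is a non-empty linear system $\Lambda\subset|p\ell H|$
such that:

{\rm (i)} $\ord_E\Lambda\geq p\xi$;

{\rm (ii)} every component of $\Bs\Lambda$ either lies in
$\Nklt(V,\Delta)$ or has codimension greater than $j$.}

{\bf Proof.} {\it Step 1. A modification over the non-klt locus.} Take a
log resolution $V^+\to V$ of $(V,\Delta)$, and write $K_{V^+}+\Delta^+$
for the pull back of $K_V+\Delta$. Choose a rational $\theta\in(0,1)$
greater than every coefficient of $\Delta^+$ that is less than $1$.
Define a divisor $\Gamma^+$ as follows. Its coefficient is $\theta$ on
every exceptional divisor and on every component of $\Delta^+$ of
coefficient at least $1$. On all other prime divisors it agrees with
$\Delta^+$.

The pair $(V^+,\Gamma^+)$ is klt. By \cite{BCHM} it has a
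$\Q$-factorial klt minimal model $\pi\colon(Y,\Gamma)\to V$ over $V$.
Let $\Delta_Y$ be the image of $\Delta^+$, and put
$\Xi=\Delta_Y-\Gamma$, so that
$$
K_Y+\Gamma+\Xi=\pi^*(K_V+\Delta).
$$
The divisor $-\Xi$ is $\pi$-nef and $\pi_*\Xi\geq0$. By the negativity
lemma \cite[Lemma 3.39]{KM}, $\Xi\geq0$. Hence no exceptional divisor of
coefficient less than $1$ in $\Delta^+$ survives on $Y$. So all
$\pi$-exceptional divisors and all components of $\Xi$ lie over
$\Nklt(V,\Delta)$. As $V$ is smooth, the exceptional locus of $\pi$ is
purely divisorial. Therefore $\pi$ is an isomorphism over the complement
of $\Nklt(V,\Delta)$.

The log discrepancy of $E$ is $-\xi$ with respect to $(Y,\Gamma+\Xi)$,
and it is positive with respect to $(Y,\Gamma)$. Thus $\ord_E\Xi>\xi$.

{\it Step 2. The linear system.} Put $a=\ell-c+r$, so that $a>j+r$, and
let
$$
L=K_Y+\Gamma+aH\sim_\Q\ell H-\Xi.
$$
The class $K_Y+rH$ is effective and $a>r$, so $L$ is big. For
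sufficiently divisible $p$, let $\Lambda$ consist of all
$D\in|p\ell H|$ with $\pi^*D\geq p\Xi$. This system corresponds to
$|pL|$, and it satisfies (i).

Choose a general effective $\Theta\sim_\Q aH$ on $Y$ such that
$(Y,\Gamma+\Theta)$ is klt. By \cite{BCHM}, a finite sequence of
divisorial contractions and flips leads to a model on which $L$ becomes
semiample. For sufficiently divisible $p$, the system $|pL|$ therefore
has no base points on the open set where all these steps are
isomorphisms.

{\it Step 3. Base components of small codimension.} Suppose that a
component $W_0$ of $\Bs\Lambda$ violates (ii). Its generic point can be
regarded as a base point of $|pL|$ on $Y$. Let $g\colon Y'\to Z$ be the
first extremal contraction of the program whose exceptional locus
contains this point. Let $W$ be a component of that locus containing it.

The map $Y'\dashrightarrow V$ is a local isomorphism at the generic
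point of $W_0$, hence at that of $W$. So $W$ is birational to a
subvariety of $V$ of codimension $i$, where $1\leq i\leq j$.

Let $\Gamma'$ and $H'$ be the images of $\Gamma$ and $H$ on $Y'$. The
transform of $|H|$ is free at the generic point of $W$. So $H'$ is
non-negative on the ray contracted by $g$. It follows that
$-(K_{Y'}+\Gamma')$ is $g$-ample, and (\ref{kawamata}) applies to the
klt pair $(Y',\Gamma')$.

Take a common resolution of $Y'$ and $V$ which is an isomorphism at the
generic point of $W$. On it, the pull back of $H'$ minus that of $H$ is
represented by an effective divisor, exceptional over $Y'$, by the
negativity lemma. This divisor does not contain the strict transform of
$W$. Let $\widetilde W$ be a resolution of that strict transform. Then
$H'-H$ is $\Q$-effective on $\widetilde W$.

Let $F$ be as in (\ref{kawamata}), and let $\widetilde F$ be the
corresponding component of a general fibre of $\widetilde W\to g(W)$.
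Then $\widetilde F$ is a resolution of $F^\nu$, and
$K_{\widetilde F}=K_{\widetilde W}|_{\widetilde F}$. Take $P$ very
ample, and let $C\subset F^\nu$ be a curve cut out by $f-1$ general
members of $|P|$. It lies in the open set over which
$\widetilde F\to F^\nu$ is an isomorphism, so we may regard it as a
curve on $\widetilde W$. By (\ref{kawamata}),
$$
(K_{\widetilde W}\cdot C)\leq((K_{Y'}+\Gamma')\cdot C)<
-a(H'\cdot C)\leq-a(H\cdot C).
$$
The curves $C$ form a covering family on $\widetilde W$. Hence
$K_{\widetilde W}+aH$ is not pseudo-effective. Since
$a>j+r\geq\max\{r-i,\,i+1\}$, this contradicts Proposition 3.1.
Q.E.D.\vspace{0.3cm}

{\bf 4.2. The iteration.} Let $b$, $\Delta$, $E$ and $\xi$ be as in
Theorem 4. Fix a rational $\tau<1$ with $\tau\ord_E\Delta>A(E)$. For
$j=b,\dots,q$ we construct effective divisors
$\Delta_j\sim_\Q\tau jH$ such that
$$
\codim\Nklt(V,\Delta_j)\geq q,\qquad
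\xi_j=\ord_E\Delta_j-A(E)>0.
$$

Put $\Delta_b=\tau\Delta$. By assumption, $\Nklt(V,\Delta_b)$ has
codimension at least $b>\tau b$. By Proposition 2.1 its codimension is
then at least $q$. This locus contains the centre of $E$, which proves
the first claim of the theorem.

Suppose that $\Delta_j$ has been constructed for some $j\leq q-1$. Apply
Proposition 4.1 with $c=\tau j$ and $\ell=2j$. The resulting system
$\Lambda_j$ has base locus of codimension at least $j+1$, so that
\begin{equation}\label{step}
\varepsilon_{j+1}(E)\geq\frac{\xi_j}{2j}.
\end{equation}
Let $G_j$ be a general $\Q$-member of $\Lambda_j$, and put
$\Delta_{j+1}=\Delta_j+\tau G_j$. By (\ref{bertini}), the non-klt locus
of $\Delta_{j+1}$ has codimension at least $j+1>\tau(j+1)$. By
Proposition 2.1 this codimension is again at least $q$. Moreover,
$$
\xi_{j+1}\geq\xi_j\left(1+\frac{\tau}{2j}\right).
$$
This completes the construction.

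Substituting these inequalities in (\ref{step}) and letting $\tau\to1$,
we obtain
$$
\varepsilon_{j+1}(E)\geq\frac{\xi}{2j}\prod_{l=b}^{j-1}\frac{2l+1}{2l}
=\frac{\xi}{2b}\prod_{l=b}^{j-1}\frac{2l+1}{2l+2}.
$$
Finally, $(2l+1)^2(4l+5)-(2l+2)^2(4l+1)=1$, so that
$$
\frac{2l+1}{2l+2}>\sqrt{\frac{l+1/4}{l+5/4}}.
$$
The product of the right hand sides telescopes, and we get
(\ref{minima}). Q.E.D. for Theorem 4, and with it for Theorems 1--3.

\end{document}
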